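\documentclass[aps,pre,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{Duration and size of Bak-Tang-Wiesenfeld avalanches\\ on both sides of the upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study complete avalanches of the Bak-Tang-Wiesenfeld sandpile on $\mathbb Z^D$. For $D\ge5$ we prove that an avalanche lasts at least $n$ parallel updates with probability of order $1/n$. For $D=4$ the same holds up to powers of $\ln n$. This establishes the mean field values $\tau_t=2$ and $z=2$ for all $D\ge4$. Below four dimensions we bound the density fluctuations of the steady state. It follows that the size exponent, if it exists, obeys $\tau_s\le10/7$ for $D=3$ and $\tau_s\le4/3$ for $D=2$. Both bounds are stronger than those given by the last wave of the avalanche.
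\end{abstract}

\maketitle

\section{Introduction}

The sandpile of Bak, Tang and Wiesenfeld (BTW) \cite{BTW} is the standard example of self-organized criticality. Its steady state is uniform on the recurrent configurations \cite{Dhar}, which correspond to spanning trees \cite{MD}. Its avalanches are described by their size $s$, area $s_d$, radius $r$ and duration $t$, with exponents $\tau_s,\tau_d,\tau_r,\tau_t$ and a dynamical exponent $z$. L\"ubeck and Usadel \cite{LU} simulated the model up to six dimensions. For $D\ge4$ they found the Bethe lattice values \cite{DM} $\tau_s=\tau_d=3/2$, $\tau_t=2$ and $z=2$. For $D=3$ they proposed $\tau_s=4/3$ and $\tau_t=8/5$.

Later progress rests on the decomposition of an avalanche into waves \cite{IKP}. Scaling arguments based on waves support the upper critical dimension $D_u=4$ and identify $z$ with the growth exponent of the loop-erased random walk \cite{Priezzhev,KLGP,AD}. We write $\beta$ for this exponent in $D=3$. It satisfies $1<\beta\le5/3$ \cite{Shiraishi}, and simulations give $\beta\approx1.624$ \cite{Wilson}.

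Bhupatiraju, Hanson and J\'arai \cite{BHJ} obtained rigorous bounds by comparing an avalanche with its last wave and with the sum over all its waves. Along these lines Hutchcroft \cite{H} determined the tails of $s$, $s_d$ and $r$ up to constants for $D\ge5$. Hutchcroft and Sousi \cite{HS} determined them up to logarithms for $D=4$. These results do not cover the duration, and we know of no proof of $\tau_t=2$ on $\mathbb Z^D$ in any dimension.

Below $D_u$ the last wave gives $\tau_s\le11/8$ for $D=2$ and $\tau_s\le2-\beta/3$ for $D=3$ \cite{BHJ,LLS}. Bou-Rabee \cite{BR} proved that planar avalanches are finite. The tails of single three-dimensional waves were found by Li, Liu and Shiraishi \cite{LLS} (see also Yan \cite{Yan}), and they imply $\tau_s\ge4/3$. A version of Ref.~\cite{LLS} also announces the equality $\tau_s=4/3$. Its argument uses an identity for the first wave which does not hold (see Sec.~\ref{sec:disc}), so we regard the equality as open.

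Two results are proved here. In Sec.~\ref{sec:low} we improve the last-wave bounds to $\tau_s\le4/3$ for $D=2$ and $\tau_s\le10/7$ for $D=3$. The proof uses no waves. It combines conservation of mass with a bound on density fluctuations. In Sec.~\ref{sec:high} we prove $\tau_t=2$ for all $D\ge4$, with bounds that match up to constants for $D\ge5$.

\section{Model and Waves}

Let $B_R=[-R,R]^D\cap\mathbb Z^D$ and $\Lambda=B_L$. All sites outside $\Lambda$ are merged into a sink $\partial$, and multiple edges are kept. The matrix $\Delta$ on $\Lambda$ has entries $2D$ on the diagonal and $-1$ for nearest neighbors. We put $g=\Delta^{-1}$. A site of height $h_x\ge2D$ topples by sending one grain along each of its edges.

A stable configuration is recurrent if and only if $\Lambda$ can be ordered so that each $h_x$ is at least the number of later neighbors of $x$. There are $Z=\det\Delta$ recurrent configurations and as many spanning trees. We take $h$ uniform among them, add a grain at the origin, and let $m(x)$ be the number of topplings at $x$. Then
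\begin{equation}
h'=h+\delta_0-\Delta m
\label{eq:balance}
\end{equation}
is again uniform, and $m(x)$ has mean $g(0,x)$ \cite{Dhar}.

The size is $s=\sum_xm(x)$. The area $s_d$ counts the toppled sites, and $r$ is their largest distance from the origin. In a parallel update every unstable site topples once. The duration $t$ is the number of updates needed to reach $h'$.

We write $P_L$ and $\langle\cdot\rangle_L$ for probabilities and averages, and drop the index for the weak limit $L\to\infty$ \cite{AJ}. The events $\{s\ge n\}$ and $\{t\ge n\}$ depend only on the heights in $B_n$, so bounds that are uniform in large $L$ pass to the limit. Exponents are understood through tails, for instance $P(t\ge n)=n^{1-\tau_t+o(1)}$, and $z=(\tau_r-1)/(\tau_t-1)$ as in Ref.~\cite{LU}. The positive constants $c$ and $C$ depend only on $D$ and may change from line to line.

A wave consists of toppling the origin once and then relaxing all other sites while the origin is held. No site topples twice in a wave. The avalanche consists of $N=m(0)$ waves $W_1,\dots,W_N$, and a wave is the last one exactly when it misses a neighbor of the origin. Let $t_i$ be the number of parallel updates in the wave $W_i$, including the toppling of the origin.

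We use the following known correspondence \cite{IKP,JR,BHJ}. The configurations from which waves start, restricted to $\Lambda\setminus\{0\}$, run exactly once through the $Zg(0,0)$ recurrent configurations of $\Lambda\setminus\{0\}$. The burning bijection, started first at $0$ and then at $\partial$, maps them onto the spanning forests rooted at $\{0,\partial\}$. The sites toppled in the $k$th update of the wave form the $k$th generation of the tree $T_0$ rooted at $0$ \cite{MD,KLGP}. Write $H$ for the number of generations of a rooted tree. Then for every $f\ge0$
\begin{equation}
\Big\langle\sum_{i=1}^Nf(W_i,t_i)\Big\rangle_L=\frac1Z\sum_{\rm forests}f\big(T_0,H(T_0)\big).
\label{eq:waves}
\end{equation}
The right side is $g(0,0)$ times an average over the uniform forest, and $g(0,0)\le C$ for $D\ge3$.

Under parallel updating different waves run at the same time. They still bound the duration from both sides.

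\begin{lemma}\label{lem:sandwich}
If $N\ge1$, then $t_N\le t\le t_1+\dots+t_N$.
\end{lemma}

\begin{proof}
A parallel update acts on a vector $k$ of toppling numbers by
\[
\Phi(k)(x)=k(x)+{\bf1}\big[(h+\delta_0-\Delta k)(x)\ge2D\big].
\]
This map is monotone. Indeed, let $k\le k'$. If $k(x)<k'(x)$, then $\Phi(k)(x)\le k'(x)$. If $k(x)=k'(x)$, the height at $x$ is at least as large for $k'$ as for $k$.

Since $\Phi(m)=m$, all iterates of a vector below $m$ stay below $m$. The duration is the least $j$ with $\Phi^j(0)=m$. Put $m_i={\bf1}_{W_1}+\dots+{\bf1}_{W_i}$. An update with the origin held is bounded above by $\Phi$, so $\Phi^{t_i}(m_{i-1})\ge m_i$. Iterating gives the upper bound.

In the last wave the origin does not become unstable again, so holding it has no effect. Hence $\Phi^j(0)\le\Phi^j(m_{N-1})\ne m$ for $j<t_N$, which is the lower bound.
\end{proof}

The past of the origin in a spanning tree is the subtree of sites whose path to $\partial$ passes through $0$. For $D\ge3$ and in the limit $L\to\infty$, let $q_0(n)$ be the probability that $H(T_0)\ge n$. Let $q_1(n)$ be the corresponding probability for the past in a uniform spanning tree. Then
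\begin{equation}
\frac{q_1(n)}{2D}\;\le\;P(t\ge n)\;\le\;\frac Cn\sum_{k=1}^nq_0(k).
\label{eq:general}
\end{equation}
For the lower bound, delete the first edge of the path from $0$ to $\partial$. This turns the past into the tree $T_0$ of a last wave, and the map is at most $2D$ to one. Now apply Eq.~(\ref{eq:waves}) and $t\ge t_N$. For the upper bound, $t\ge n$ implies $\sum_i\min(t_i,n)\ge n$. Markov's inequality and Eq.~(\ref{eq:waves}) then give the claim.

We need the following estimates for trees, taken from Refs.~\cite{LLS}, \cite{HS} and \cite{H} respectively:
\begin{align}
D=3:&& q_1(n)&\ge n^{-(3-\beta)/\beta+o(1)}, & q_0(n)&\le n^{-1/\beta+o(1)},\label{eq:q3}\\
D=4:&& q_1(n)&\ge c(\ln n)^{1/3}/n, & q_0(n)&\le(\ln n)^{2/3+o(1)}/n,\label{eq:q4}\\
D\ge5:&& q_1(n)&\ge c/n, & q_0(n)&\le C/n.\label{eq:q5}
\end{align}
Some are stated there for the intrinsic diameter, which lies between $H-1$ and $2(H-1)$. Standard facts on random walks and Wilson's algorithm can be found in Refs.~\cite{LL,LP}.

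\section{$D\le3$}
\label{sec:low}

\begin{theorem}\label{thm:size}
For $D=2,3$ and all $n\ge1$,
\begin{equation}
\langle\min(s,n)\rangle=\sum_{k=1}^nP(s\ge k)\;\ge\;c\,n^{4/(D+4)}.
\label{eq:size}
\end{equation}
Hence $P(s\ge n)\ge c\,n^{-D/(D+4)}$ for infinitely many $n$. If $\tau_s$ exists, then $\tau_s\le4/3$ for $D=2$ and $\tau_s\le10/7$ for $D=3$.
\end{theorem}

On average one grain leaves a region for each grain added. A typical configuration can only release as many grains as the fluctuations of its mass allow. A bound on these fluctuations therefore limits how rare the transporting avalanches can be.

Fix a smooth function $\varphi:\mathbb R^D\to[0,1]$ with $\varphi(0)=1$ and support in $(-2,2)^D$. Put $\phi(x)=\varphi(x/R)$, $\phi(\partial)=0$ and
\[
X=\sum_x\phi(x)\big(h_x-\langle h_x\rangle_L\big).
\]

\begin{lemma}\label{lem:fluct}
For $D=2,3$, $R\ge36$ and $L\ge10R$ we have $\langle|X|\rangle_L\le CR^{D/2}$.
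\end{lemma}

This order corresponds to the roughness exponent $(4-D)/2$ of the related charge density wave problem \cite{NM}.

\begin{proof}[Proof of Theorem \ref{thm:size}]
By Lemma~\ref{lem:fluct} we can choose $K=CR^{D/2}$ with $P_L(|X|\le K-1)\ge1/2$. By Eq.~(\ref{eq:balance}) the avalanche changes $X$ into $X+1-\ell$, where
\[
\ell=\sum_xm(x)\,\Delta\phi(x),\qquad|\ell|\le Cs/R^2.
\]
Let $\chi(u)=\max(-K,\min(u,K))$. Since $X+1-\ell$ has the same law as $X$,
\[
\tfrac12\le\langle\chi(X+1)-\chi(X)\rangle_L=\langle\chi(X+1)-\chi(X+1-\ell)\rangle_L\le\langle\min(|\ell|,2K)\rangle_L.
\]
Thus $\langle\min(s,CR^{2+D/2})\rangle_L\ge cR^2$. Letting $L\to\infty$ and taking $R$ of order $n^{2/(D+4)}$ gives Eq.~(\ref{eq:size}) for large $n$. Small $n$ are covered by decreasing $c$. The other statements follow from Eq.~(\ref{eq:size}).
\end{proof}

The proof of the lemma uses the depth-first burning bijection of Perkinson, Yang and Yu \cite{PYY}. It is known that moments of the total mass count spanning trees with extra edges, and that the mean is related to erased loops \cite{LevP,KW}. Here we estimate such counts with the spatial weight $\phi$.

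\begin{proof}[Proof of Lemma \ref{lem:fluct}]
\emph{Step 1: heights from cycles.}
Fix an order of the edges at every vertex. Given a spanning tree $T$, start at $\partial$ and scan the edges of the current vertex in order. Skip an edge that leads to a visited vertex. If an edge leads to an unvisited site $x$, move to $x$ when the edge is in $T$, and otherwise give $x$ a mark. When the list is exhausted, return to the parent and continue its list.

Let $\kappa_x$ be the final number of marks at $x$, and put $h_x=2D-1-\kappa_x$. The marks and the tree edge into $x$ use distinct edges from earlier vertices, so $h$ is recurrent. We recover $T$ from $h$ by repeating the search and moving to $x$ exactly when it already has $\kappa_x$ marks. Thus $T\mapsto h$ is injective, hence bijective, and we may take $T$ uniform.

An edge $e\notin T$ closes a cycle $\gamma_e$. Its \emph{apex} $v_e$ is the vertex of $\gamma_e$ nearest to $\partial$ in $T$. Orient $\gamma_e$ so that it leaves $v_e$ along the earlier of its two edges there, and let $e^-$ and $e^+$ be the tail and head of $e$. The search explores the earlier side of the cycle first. So $e$ gives one mark, to $e^+$, unless $e^+=v_e$. In that case it gives none, and we call $e$ \emph{active}. Therefore
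\begin{equation}
\sum_x\phi(x)\kappa_x=Y_++Y_--F[f_0],
\label{eq:split}
\end{equation}
where $f_0(\gamma,v)=\phi(v)$ and
\[
Y_\pm=\frac12\sum_{e\notin T}\big[\phi(e^+)\pm\phi(e^-)\big],\qquad F[f]=\sum_{e\ {\rm active}}f(\gamma_e,v_e).
\]
It suffices to show that each term in Eq.~(\ref{eq:split}) has mean absolute deviation at most $CR^{D/2}$.

For disjoint edge sets $A,A'$ the uniform tree satisfies \cite{FM,LP}
\begin{equation}
P_L(A\cup A'\subset T)\le P_L(A\subset T)\,P_L(A'\subset T).
\label{eq:negative}
\end{equation}
The coefficients in $Y_+$ are nonnegative and do not depend on the orientation. Hence $\Var Y_+\le CR^D$.

\emph{Step 2: counting.}
The apex and orientation of $\gamma_e$ depend only on the graph $T\cup\{e\}$. Let $Z\lambda(\gamma,v)$ be the number of connected spanning subgraphs whose only cycle is $\gamma$, with apex $v$. Put $\lambda(\gamma)=\sum_v\lambda(\gamma,v)$. For any $e\in\gamma$ we have $\lambda(\gamma)=P_L(\gamma\setminus e\subset T)$. For fixed $e$ these events are disjoint, so for every edge $e$ and site $x\in\Lambda$
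\begin{equation}
\sum_{\gamma\ni e}\lambda(\gamma)\le1,\qquad\sum_{\gamma\ni x}\lambda(\gamma)\le2D.
\label{eq:through}
\end{equation}
In each such subgraph exactly one choice of $e\in\gamma$ is active. Thus
\begin{equation}
\langle F[f]\rangle_L=\sum_{\gamma,v}f(\gamma,v)\lambda(\gamma,v).
\label{eq:mean}
\end{equation}

For second moments we group the triples $(T,e,e')$ with distinct $e,e'\notin T$ by the graph $G=T\cup\{e,e'\}$. There are three types.
\begin{enumerate}
\item[(a)] $G$ has two vertex-disjoint cycles.
\item[(b)] $G$ has two cycles with exactly one common vertex, called a junction.
\item[(c)] The cycles of $G$ are formed by three internally disjoint paths (arms) between two junctions $x_1,x_2$.
\end{enumerate}
In types (a) and (b) the edges $e,e'$ range freely over the two cycles, whose apexes and orientations depend only on $G$. In type (b) the junction is the apex of at least one cycle.

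In type (c) the edges lie on different arms, and $\gamma_e$ consists of the two arms that avoid $e'$. Let $x_0$ be the first vertex of the arms reached from $\partial$. Cutting at $x_0$ divides the arms into at most four segments. The apex $v_e$ is $x_0$ if $x_0\in\gamma_e$. Otherwise it is the junction reached from $x_0$ along its arm without crossing $e'$. Both apexes and both orientations therefore stay fixed while $(e,e')$ runs over a given pair of segments. There are at most ten such ordered pairs.

A graph with a junction at $x\in\Lambda$ is a spanning tree plus two edges at $x$. Consequently
\begin{equation}
\#\{G:\ G\text{ has a junction in }B_{2R}\}\le CR^DZ.
\label{eq:junction}
\end{equation}

\emph{Step 3: the term $Y_-$.}
The diagonal terms of $\langle Y_-^2\rangle_L$ contribute at most $CR^D$. For $G$ of type (a) or (b), the sum over $e$ telescopes around its cycle and vanishes. For type (c), each pair of segments gives a product of two telescoping sums, each at most $1$ in absolute value. One of them runs over a whole arm and equals $\pm[\phi(x_1)-\phi(x_2)]$. It vanishes unless a junction lies in $B_{2R}$. By Eq.~(\ref{eq:junction}), $\langle Y_-^2\rangle_L\le CR^D$.

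\emph{Step 4: the variance of $F[f]$.}
Let $0\le f(\gamma,v)\le\phi(v)$. An active edge ends at its apex, so the diagonal terms of $\langle F[f]^2\rangle_L$ contribute at most $CR^D$.

In type (c) each pair of segments contains at most one pair of active edges. These edges lie on different arms, so at least one of their apexes is a junction. The same is true in type (b). By Eq.~(\ref{eq:junction}) these two types contribute at most $CR^D$.

Let $Z\lambda(\gamma,v;\gamma',v')$ count the graphs of type (a) with given cycles and apexes. Subtracting the square of Eq.~(\ref{eq:mean}) gives
\begin{equation}
\Var F[f]\le CR^D+\sum_{\gamma\cap\gamma'=\emptyset}\ \sum_{v,v'}f(\gamma,v)f(\gamma',v')\big[\lambda(\gamma,v;\gamma',v')-\lambda(\gamma,v)\lambda(\gamma',v')\big].
\label{eq:variance}
\end{equation}

We split $f_0=f_1+f_2+f_3$. Here $f_1(\gamma,v)=\min_\gamma\phi$. The remainder $\phi(v)-\min_\gamma\phi$ vanishes for cycles through $\partial$, whose apex is $\partial$. For the other cycles we assign it to $f_2$ if $\gamma$ has diameter at most $\sqrt R$ in the maximum norm, and to $f_3$ otherwise.

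The function $f_1$ does not depend on the apex. Summing the bracket in Eq.~(\ref{eq:variance}) over $v,v'$ gives the covariance of the events $\gamma\setminus e\subset T$ and $\gamma'\setminus e'\subset T$. By Eq.~(\ref{eq:negative}) it is not positive. Hence $\Var F[f_1]\le CR^D$.

The remainder is at most the sum of $|\phi(x)-\phi(y)|$ over the edges $\{x,y\}$ of $\gamma$. By Eqs.~(\ref{eq:through}) and (\ref{eq:mean}), the nonnegative variable $F[f_2+f_3]$ has mean at most $CR^{D-1}$. This completes the proof for $D=2$. From now on $D=3$.

\emph{Step 5: small cycles.}
For $S\subset\Lambda$ put
\[
d(S)=\det\Delta_{\Lambda\setminus S}/Z=\det\big(g(x,y)\big)_{x,y\in S}.
\]
Fischer's inequality gives $d(\gamma\cup\gamma')\le d(\gamma)d(\gamma')$ for disjoint cycles in $\Lambda$. Give the simple random walk from a site the total weight $2D$. For $v\in\gamma$, consider the walk from $v$ until it returns to $\gamma$ or reaches $\partial$, and define three weights:
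\begin{itemize}
\item $a$, for walks that reach $\partial$ without meeting $\gamma'$;
\item $b$, for walks that meet $\gamma'$;
\item $\tilde b\le b$, for walks that meet $\gamma'$ and end on $\gamma$.
\end{itemize}
The weight of the walks that end at $\partial$ is $\epsilon=\epsilon(\gamma,v)=a+b-\tilde b$. Primed quantities are defined from $v'$ with the cycles exchanged.

Contract each cycle to one vertex whose outgoing edges are those of its apex. The graphs to be counted become spanning trees directed towards $\partial$. The directed matrix-tree theorem, with the Schur complement taken onto the contracted vertices, gives
\[
\lambda(\gamma,v)=d(\gamma)\,\epsilon,\qquad
\lambda(\gamma,v;\gamma',v')=d(\gamma\cup\gamma')\det\begin{pmatrix}a+b&-b\\-b'&a'+b'\end{pmatrix}.
\]
The determinant equals $aa'+ab'+a'b$, which is at most $\epsilon\epsilon'+a'\tilde b+a\tilde b'$. Since $a\le\epsilon$ and $a'\le\epsilon'$, the bracket in Eq.~(\ref{eq:variance}) is at most
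\begin{equation}
\lambda(\gamma',v')\,d(\gamma)\,\tilde b+\lambda(\gamma,v)\,d(\gamma')\,\tilde b'.
\label{eq:excess}
\end{equation}

Let $p_\gamma(x)$ be the probability that the walk from $x$ meets $\gamma$ before $\partial$. By reversing paths, the walks from all $v\in\gamma$ that visit a site $x\notin\gamma$ have total weight at most $2Dp_\gamma(x)$. Thus
\[
\sum_{v\in\gamma}\tilde b\le2D\sum_{x\in\gamma'}p_\gamma(x)^2.
\]
We have $f_2\le CR^{-1/2}$, and cycles with $f_2\ne0$ lie in $B_{3R}$. Insert Eq.~(\ref{eq:excess}) into Eq.~(\ref{eq:variance}), use the symmetry of its two terms, and sum over $\gamma'$ with Eq.~(\ref{eq:through}). This gives
\[
\Var F[f_2]\le CR^3+\frac CR\sum_{\gamma\subset B_{3R}}d(\gamma)\sum_{x\in B_{3R}}p_\gamma(x)^2.
\]

The last-exit decomposition reads $p_\gamma(x)=\sum_{v\in\gamma}g(x,v)\epsilon(\gamma,v)$, and $g(x,v)\le C/(1+|x-v|)$. By the triangle inequality in $\ell^2$, the inner sum above is at most $CR\,[\sum_v\epsilon(\gamma,v)]^2$. Moreover $d(\gamma)\sum_v\epsilon(\gamma,v)=\lambda(\gamma)$ and $\sum_v\epsilon(\gamma,v)\le2D|\gamma|$. Using Eq.~(\ref{eq:through}) once more,
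\[
\Var F[f_2]\le CR^3+C\sum_{\gamma\subset B_{3R}}\lambda(\gamma)|\gamma|\le CR^3.
\]

\emph{Step 6: large cycles.}
Start one walk along each edge of $\partial$, stop it on its return to $\partial$, and erase its loops in $\Lambda$ chronologically. Fix a self-avoiding path $(\partial,y_1,\dots,y_k)$, including its first edge, and an edge at $y_k$. Consider the times at which the erased path equals this path and the next step uses this edge. Decomposing at the successive last visits to $y_1,\dots,y_k$ shows that the mean number of such times is
\[
\prod_{j=1}^k\big(\Delta_{\Lambda\setminus\{y_1,\dots,y_{j-1}\}}\big)^{-1}(y_j,y_j)=d(\{y_1,\dots,y_k\}).
\]
Now $Zd(S)$ counts the forests rooted at $S\cup\{\partial\}$. Sum over the paths that run from $\partial$ to a cycle $\gamma\subset\Lambda$ and then around it in a given direction. Each graph counted by $Z\lambda(\gamma)$ occurs once. So $\lambda(\gamma)$ is the mean number of times that $\gamma$ is erased with this direction.

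Let $S_1\subset S_2\subset S_3\subset B_{3R}$ be concentric cubes of radii $\rho,2\rho,3\rho$. For $k=1,2$ let $N_k$ count the passages of the walks from $S_k$ to the complement of $S_{k+1}$. Deleting a loop increases neither count. Suppose the loop meets $S_1$ and leaves $S_3$. Deleting it lowers $N_2$ if its base point is in $S_2$, and lowers $N_1$ otherwise. Hence at most $N_1+N_2$ such loops are erased.

The mean number of walks that reach $S_k$ is the conductance between $S_k$ and $\partial$, which is at most $C\rho$. After each passage a walk returns to $S_k$ with probability at most $1-c$. So $N_1+N_2$ has mean at most $C\rho$.

For $6\le u\le R$, cover $B_{2R}$ by $C(R/u)^3$ cubes of radius $\lfloor u/6\rfloor$ centered in $B_{2R}$. It follows that the cycles in $\Lambda$ which meet $B_{2R}$ and have diameter above $u$ have total $\lambda$-weight at most $CR^3/u^2$. Since $f_3\le C\min(\operatorname{diam}\gamma,R)/R$, Eq.~(\ref{eq:mean}) gives
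\[
\langle F[f_3]\rangle_L\le\frac CR\left(\sqrt R\,\frac{R^3}{R}+\int_{\sqrt R}^R\frac{R^3}{u^2}\,du\right)\le CR^{3/2}.
\]
As $F[f_3]\ge0$, this bounds its mean absolute deviation and completes the proof.
\end{proof}

For the duration in $D=3$, Eqs.~(\ref{eq:general}) and (\ref{eq:q3}) give
\begin{equation}
n^{-(3-\beta)/\beta+o(1)}\le P(t\ge n)\le n^{-1/\beta+o(1)}.
\label{eq:duration3}
\end{equation}

\section{$D\ge4$}
\label{sec:high}

\begin{theorem}\label{thm:duration}
For $D\ge5$ and all $n\ge1$,
\begin{equation}
\frac cn\le P(t\ge n)\le\frac Cn.
\label{eq:duration5}
\end{equation}
For $D=4$, as $n\to\infty$,
\begin{equation}
\frac{c(\ln n)^{1/3}}n\le P(t\ge n)\le\frac{(\ln n)^{5/3+o(1)}}n.
\end{equation}
In particular $\tau_t$ exists and equals $2$ for every $D\ge4$.
\end{theorem}

The case $D=4$ and the lower bound for $D\ge5$ follow from Eqs.~(\ref{eq:general}), (\ref{eq:q4}) and (\ref{eq:q5}). For the remaining bound, Eq.~(\ref{eq:general}) loses a factor $\ln n$, because a long avalanche might consist of many short waves. We exclude this by sorting the waves according to the marked sites they contain. Marked sites are also used, in a different way, in Ref.~\cite{BR}. Our first lemma is deterministic. It may be compared with the bound on $N$ by the avalanche radius in Ref.~\cite{BHJ}.

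\begin{lemma}\label{lem:miss}
If $0<|y|\le L/4$, at most $C|y|^2$ waves of any avalanche miss $y$.
\end{lemma}

\begin{proof}
The number of waves that miss $x$ is $k(x)=N-m(x)\ge0$, and $k(0)=0$. By Eq.~(\ref{eq:balance}), $|\Delta k|\le2D$ in the Euclidean ball of radius $2|y|$ about the origin. Let $w\ge0$ be the harmonic function in this ball with the boundary values of $k$. Then $|k-w|$ is bounded by the mean exit time of the walk from the ball, which is at most $9|y|^2$. Hence $w(0)\le9|y|^2$. The Harnack inequality gives $w(y)\le Cw(0)$, and so $k(y)\le C|y|^2$.
\end{proof}

\begin{lemma}\label{lem:hit}
Let $D\ge5$, $y\in\Lambda\setminus\{0\}$ and $u>0$. The mean number of waves with $y\in W_i$ and $t_i\ge u$ is at most $C|y|^{4-D}/u$.
\end{lemma}

\begin{proof}
By Eq.~(\ref{eq:waves}) it suffices to bound the probability that $y\in T_0$ and $H(T_0)\ge u$. Begin Wilson's algorithm at $y$. Then $y\in T_0$ exactly when the walk reaches $0$ before $\partial$. On this event let $\pi$ be its loop erasure and $|\pi|$ the number of sites on it.

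Given $\pi$, the remaining edges form a uniform forest rooted at $\pi\cup\{\partial\}$. Enlarging the set of roots makes a uniform forest stochastically smaller \cite{FM,LP}. So the tree attached to $v\in\pi$ is stochastically contained in the infinite-volume tree $T_0$, translated to $v$.

If $H(T_0)\ge u$, then either $|\pi|\ge u/2$ or one of the attached trees has at least $u/2$ generations. By Eq.~(\ref{eq:q5}) the conditional probability of this is at most $C|\pi|/u$. Finally, a site $x$ can lie on $\pi$ only if the walk visits $x$ and then $0$. Therefore
\[
\big\langle|\pi|\,{\bf1}[y\in T_0]\big\rangle_L\le C\sum_x(1+|y-x|)^{2-D}(1+|x|)^{2-D}\le C|y|^{4-D}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bound in Eq.~(\ref{eq:duration5})]
Let $y_j=(2^j,0,\dots,0)$, choose $J$ with $2^J\ge n$, and take $L\ge2^{J+2}$. The site $y_J$ topples with probability at most $g(0,y_J)\le C/n$, so we may assume that it does not topple.

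Say that a wave has class $j\le J$ if $y_j$ is the first of the sites $y_0,y_1,\dots$ that it misses. By Lemma~\ref{lem:miss} an avalanche has at most $M_j=C4^j$ waves of class $j$. For all $u>0$, the mean number $\mu_j(u)$ of waves of class $j$ with $t_i\ge u$ satisfies
\begin{equation}
\mu_j(u)\le C2^{-j}/u.
\label{eq:class}
\end{equation}
For $j\ge1$ this follows from Lemma~\ref{lem:hit} with $y=y_{j-1}$. For $j=0$ it follows from Eqs.~(\ref{eq:waves}) and (\ref{eq:q5}) and the same comparison with infinite volume.

Put $u_j=n/[2(j+1)^2]$, so that $\sum_ju_j<n$. If $t\ge n$, then by Lemma~\ref{lem:sandwich} the waves of some class $j$ have total duration at least $u_j$. Those shorter than $a_j=u_j/(2M_j)$ contribute at most $u_j/2$. Hence
\[
V_j=\sum_{W_i\ {\rm of\ class}\ j}\min(t_i,u_j)\,{\bf1}[t_i\ge a_j]
\]
is at least $u_j/2$ for this $j$. On the other hand, Eq.~(\ref{eq:class}) gives
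\[
\langle V_j\rangle_L=a_j\mu_j(a_j)+\int_{a_j}^{u_j}\mu_j(u)\,du\le C2^{-j}\big[1+\ln(2M_j)\big]\le C(j+1)2^{-j}.
\]
By Markov's inequality,
\[
P_L(t\ge n)\le\frac Cn+\frac Cn\sum_{j\ge0}(j+1)^32^{-j}\le\frac Cn.
\]
Letting $L\to\infty$ completes the proof.
\end{proof}

\section{Discussion}
\label{sec:disc}

\begin{table}[t]
\caption{Size and duration exponents. Inequalities apply whenever the exponent exists. Note that $2-\beta/3\ge13/9>10/7$.}
\label{tab}
\begin{ruledtabular}
\begin{tabular}{lcccc}
 & $D=2$ & $D=3$ & $D=4$ & $D\ge5$\\
\hline
$\tau_s$, simulations \cite{LU} & $1.293$ & $4/3$ & $3/2$ & $3/2$\\
$\tau_s$, earlier bounds \cite{BHJ,H,HS,LLS} & $\le11/8$ & $[4/3,\,2-\beta/3]$ & $3/2$ & $3/2$\\
$\tau_s$, Theorem \ref{thm:size} & $\le4/3$ & $\le10/7$ & & \\
$\tau_t$, simulations \cite{LU} & $3/2$ & $8/5$ & $2$ & $2$\\
$\tau_t$, Eq.~(\ref{eq:duration3}) and Theorem \ref{thm:duration} & & $[1+1/\beta,\,3/\beta]$ & $2$ & $2$\\
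\end{tabular}
\end{ruledtabular}
\end{table}

Table~\ref{tab} collects the results. Since $\tau_r=3$ for $D\ge4$ \cite{H,HS}, Theorem~\ref{thm:duration} gives $z=2$ there. For $D\ge5$ the tail $P(r\ge n)$ is of order $n^{-2}$ \cite{H}. Dividing the tail bounds gives, for all $A\ge1$,
\[
P(t\ge An^2\mid r\ge n)\le C/A,\qquad P(r^2\ge An\mid t\ge n)\le C/A.
\]
This is a precise form of the scaling law $t\sim r^2$.

In three dimensions Eq.~(\ref{eq:duration3}) shows that the value $\tau_t=8/5$ proposed in Ref.~\cite{LU} is possible only if $\beta=5/3$. With the numerical value of $\beta$ it gives $\tau_t\ge1.615$. This supports the scaling arguments of Refs.~\cite{KLGP,AD}.

We now explain why we do not use the avalanche lower bounds announced in Ref.~\cite{LLS}. They rest on the claim that the \emph{first} wave belongs to a family $\mathcal A$ of sets with probability $g(0,0)P_L(T_0\in\mathcal A)$, whenever each member of $\mathcal A$ contains a neighbor of the origin. By Eq.~(\ref{eq:waves}), this expression is the mean number of \emph{all} waves in $\mathcal A$. The claim would therefore imply that a second wave never contains a neighbor of the origin.

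However, if $h=2D-1$ on $B_2$, the first wave contains $B_2$ and the second contains $B_1$. This event has probability at least $(2D)^{-|B_2|}$ for every $L\ge2$, because raising heights preserves recurrence. The objection does not affect the tree estimates (\ref{eq:q3}), and it does not show that the announced exponents are wrong. A proof of them would supersede the case $D=3$ of Theorem~\ref{thm:size}.

\section{Conclusions}

We have proved that the duration of BTW avalanches has the mean field exponent $\tau_t=2$ in every dimension $D\ge4$, and we have found its tail up to constants for $D\ge5$. Together with Refs.~\cite{H,HS}, this establishes the values of $\tau_s$, $\tau_d$, $\tau_t$ and $z$ reported in Ref.~\cite{LU} for $D\ge4$. Below the upper critical dimension, density fluctuations give $\tau_s\le10/7$ for $D=3$ and $\tau_s\le4/3$ for $D=2$.

We have not determined the exact exponents for $D\le3$ or the exact logarithmic correction for $D=4$. Theorem~\ref{thm:size} bounds the summed tail for every $n$, but the tail itself only along a sequence.

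\end{document}
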